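\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ddc}{dd^c}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
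\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\PSH}{PSH}

\begin{document}
\title{Potentials of closed positive currents on Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a closed positive $(1,1)$-current in the sense of Chambert-Loir and Ducros has local plurisubharmonic potentials. We work on the analytification of a smooth projective variety over $k(\!(t)\!)$, with $k$ algebraically closed of characteristic zero.

We prove that potentials always exist on surfaces. In any dimension they exist near every point whose residue field has transcendence degree at most two. At a divisorial point we find the exact obstruction, which is a linear form on a Griffiths group of one-cycles. As an application, the closed positive $(1,1)$-currents of degree one on a Berkovich projective space of any dimension are the curvatures of the singular semipositive metrics of Boucksom, Favre and Jonsson.
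\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a complex manifold, a closed positive $(1,1)$-current is locally $\ddc u$ for a plurisubharmonic (psh) function $u$. This is the $\ddc$-lemma for positive currents. It allows one to pass freely between currents and singular metrics, and much of pluripotential theory rests on it. Our aim is to find out when its analogue holds on Berkovich spaces.

We first recall the background. Non-Archimedean pluripotential theory has two foundations. Boucksom, Favre and Jonsson \cite{BFJ16} define singular semipositive metrics as decreasing limits of metrics given by nef models. They show that these metrics form a compact space modulo scaling, and they use this space to solve Monge--Amp\`ere equations \cite{BFJ15}. As they explain, its complex counterpart is the space of closed positive currents in a cohomology class. Independently, Chambert-Loir and Ducros \cite{CLD} constructed differential forms and currents on Berkovich spaces, by pulling back the superforms of Lagerberg \cite{Lag} under tropicalization maps.

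A semipositive metric has a closed positive curvature current. The problem is the converse: does every closed positive $(1,1)$-current arise locally in this way? On curves this is the Poisson equation of Thuillier's potential theory \cite{Thu,Wan}. To our knowledge the problem was open in every higher dimension, even on the projective plane. The complex proof does not carry over, since there is no convolution on a Berkovich space and its tropical charts are singular polyhedral complexes.

\subsection{Existence of local potentials}
Let $k$ be an algebraically closed field of characteristic zero, let $K=k(\!(t)\!)$, and let $X$ be a smooth, projective, geometrically connected $K$-variety of dimension $n\ge2$. We write $\ddc$ for the operator $d'd''$ of \cite{CLD}. We require potentials to be psh in the following strong sense.

\begin{definition}\label{def:psh}
A function $u\colon V\to\R\cup\{-\infty\}$ on an open subset of $X^\an$ is \emph{psh} if it is finite at divisorial points and is locally the pointwise limit of a decreasing net of functions
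\[
c\,\log\max\{|g_1|,\dots,|g_r|\}.
\]
Here $c\in\Q_{>0}$, and the $g_i$ are rational functions with no poles and no common zero on the open set in question.
\end{definition}

Such a function defines a closed positive current $\ddc u$ (Proposition~\ref{prop:psh}). We call $u$ a \emph{psh potential} of this current.

\begin{theoremA}
Let $T$ be a closed positive $(1,1)$-current on an open subset $U$ of $X^\an$. Let $x\in U$ be a point such that the residue field of $\mathcal H(x)$ has transcendence degree at most two over $k$. Then $T$ has a psh potential near $x$.

In particular, if $X$ is a surface, then every closed positive $(1,1)$-current has local psh potentials.
\end{theoremA}

In any dimension, the hypothesis holds at rigid points and at interior points of faces of dimension at least $n-2$ of a skeleton.

\subsection{The obstruction at a divisorial point}
For a smooth projective $k$-variety $E$, let $\Griff(E)$ be the space of numerically trivial one-cycles with rational coefficients, modulo algebraic equivalence. It is unchanged by smooth blow-ups and by passing to projective bundles. It vanishes if $\dim E\le2$ or if $E$ is rational. It can be nonzero for threefolds \cite{Gri}.

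Let $E$ be a component of the special fiber of an SNC model of $X$. Let $x_E$ be the associated divisorial point, and let $\tube E$ be the open set of points that reduce to $E$. When $x_E\in U$, we construct in Section~\ref{sec:cycles} a $\Q$-linear form
\[
\gamma_E(T)\colon\Griff(E)\longrightarrow\R .
\]

\begin{theoremB}
Let $T$ be a closed positive $(1,1)$-current on $U$, and assume $x_E\in U$.
\begin{enumerate}
\item $T$ has a psh potential near $x_E$ if and only if $\gamma_E(T)=0$.
\item If $\gamma_E(T)=0$ and $\tube E$ is relatively compact in $U$, then $T$ has a psh potential near every point of $\tube E$.
\end{enumerate}
\end{theoremB}

For a current on all of $X^\an$, the existence of local potentials everywhere is thus decided at the finitely many vertices of any one SNC model. It is automatic if the components of that model are rational. We do not know whether $\gamma_E(T)$ can be nonzero. In dimension at least three, we therefore obtain a criterion at these points, and not an unconditional existence theorem.

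\subsection{Currents on projective space}
Let $\omega$ be the curvature of the standard model metric of $\cO(1)$ on $\PP^{n,\an}$. Let $\PSH_\omega$ be the space of $\omega$-psh functions of \cite{BFJ16}. The \emph{degree} of a closed positive $(1,1)$-current $T$ is the mass of $T\wedge\omega^{n-1}$.

\begin{theoremC}
For every $n\ge2$, the map $\varphi\mapsto\omega+\ddc\varphi$ is a homeomorphism from $\PSH_\omega/\R$ onto the set of closed positive $(1,1)$-currents of degree one on $\PP^{n,\an}$, with its weak topology.
\end{theoremC}

We outline the proofs. Bedford--Taylor theory gives the product of $T$ with $n-1$ curvature forms of model metrics. Our main step shows that these products respect all the relations among the corresponding divisors in the Chow ring of a component $E$, modulo algebraic equivalence. The proof uses a Chern character built from flags. As a result, $T$ has a degree on every curve in the special fiber.

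If this degree is numerical on $E$, it stays numerical under blow-ups, and each blow-up determines one new value of the potential. A comparison principle then shows that the function obtained is psh.

\subsection{Related work and further directions}
Lagerberg \cite{Lag} proved that closed positive $(1,1)$-supercurrents on $\R^n$ have convex potentials. Burgos Gil, Gubler, Jell and K\"unnemann \cite{BGJK} compared closed positive currents on tropical toric varieties with invariant complex currents. Various notions of positivity for functions and metrics on Berkovich spaces are studied in \cite{GK,GR,Wu}. Our problem differs from theirs in that the potential is not given. Bloch, Gillet and Soul\'e \cite{BGS} have a $\ddc$-lemma for currents defined as compatible systems of cycle classes on special fibers. Much of our work consists in attaching such a system to an analytic current.

Several of our tools have earlier sources. Tropical cohomology over a trivially valued field is related to Chow groups by Mikami \cite{Mik}, through Milnor $K$-theory. The generation statement in Proposition~\ref{prop:relations} is known, see \cite{MPS}; our concern there is with the relations. Lemma~\ref{lem:ample} is a form of the local nature of semipositivity, compare \cite{CLD,GK}.

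In Section~\ref{sec:reg} we make a local approximation problem global by taking a maximum with a large multiple of an ample weight. This gluing is classical, and Amini, Piquerez and Wu use it for the same purpose on tropical varieties \cite[\S5]{APW}. We combine it with the orthogonality property and with a comparison argument of the kind used in \cite{BT,BFJ15}.

The main question left is whether $\gamma_E(T)$ always vanishes. It seems to be tied to the following question on cycles. If a linear form on the one-cycles of $E$ modulo algebraic equivalence is nonnegative on effective cycles, must it factor through numerical equivalence?

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects facts on models, currents and psh functions. In Section~\ref{sec:cycles} we multiply currents by algebraic cycles. The potential is constructed in Section~\ref{sec:potential} and shown to be psh in Section~\ref{sec:reg}. Theorems A, B and C are proved in Section~\ref{sec:proofs}.

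\subsection{Notation and conventions}
\begin{itemize}
\item We normalize $|t|=e^{-1}$. A \emph{model} is an integral, flat, projective $k[\![t]\!]$-scheme $\cX$ with generic fiber $X$. It is \emph{SNC} if it is regular and its special fiber $\cX_0$ has simple normal crossing support.
\item For a closed subset $Z\subset\cX_0$, the \emph{tube} $\tube Z=\red^{-1}(Z)$ is open in $X^\an$.
\item Chow groups have rational coefficients. Their quotients by algebraic equivalence are written $A^p$ and $A_p$. For intersection theory we refer to \cite{Ful}.
\item We often omit pullbacks from the notation.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Models}\label{subsec:models}
We follow \cite{BFJ16}. A vertical Cartier divisor $D$ on a model defines a continuous function $f_D=-\log|g|$ on $X^\an$, where $g$ is a local equation of $D$. If $D$ is effective, then $f_D\ge0$, and $\{f_D>0\}$ is the tube of the support of $D$. A vertical ideal $I$ defines $f_I=-\log|I|$ in the same way.

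\emph{Model functions} are the rational linear combinations of these functions, and \emph{real model functions} are the real ones. Model functions are stable under maxima and dense in $C^0(X^\an)$. By truncation, those with compact support in an open set $V$ are dense in $C_c(V)$, and each of them is a sum of model functions subordinate to any given open cover. A line bundle $\cL$ on a model defines a model metric with curvature $c_1(\cL)$. Its \emph{weight} in a rational local frame $s$ is $-\log\|s\|$. The weight agrees with a model function near any compact set on which it is defined.

A blow-up of an SNC model is \emph{admissible} if its center is a smooth connected subvariety of $\cX_0$, of codimension at least two in $\cX$, that has simple normal crossings with $\cX_0$. Every vertical ideal becomes invertible after a sequence of admissible blow-ups with centers over its zero set \cite{Tem}.

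Let $\cX$ be SNC, with $\cX_0=\sum b_iE_i$. The points $x_i=x_{E_i}$ are the \emph{vertices} of $\cX$. The functions $e_i=b_if_{E_i}$ are nonnegative and sum to one. A real model function determined on $\cX$ satisfies $f=\sum f(x_i)e_i$. Let $\cA$ be ample on $\cX$ and let $N$ be a vertical $\R$-divisor. The Hodge index theorem for fibers states that
\begin{equation}\label{eq:hodge}
N^2\cdot\cA^{n-1}=0\quad\Longrightarrow\quad N\in\R\,\cX_0 .
\end{equation}

A metric on an ample line bundle is \emph{Fubini--Study} (FS) if some power of it comes from a globally generated line bundle on a model. Its weights have the form appearing in Definition~\ref{def:psh}.

\begin{lemma}\label{lem:exhaustion}
Let $V$ be a neighborhood of $x\in X^\an$. There exist an ample line bundle $L$, an FS metric on $L$ and a section $s$ such that $\psi=-\log\|s\|$ satisfies $\psi(x)=-1$ and $\{\psi\le1\}\subset V$.
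\end{lemma}

\begin{proof}
Basic neighborhoods of $x$ are given by inequalities $|g|<r$ and $|g|>r$, with $g$ regular on an affine open set. We remove those of the second kind by inverting $g$, and we replace each $g$ by a suitable $t^pg^q$. We obtain a section $s$ of an ample bundle $L$, nonzero at $x$, and regular functions $g_a$ on $\{s\ne0\}$ such that $|g_a(x)|\le1$ and $\{\max|g_a|\le e^2\}\subset V$.

After passing to a power of $L$, the $g_as$ extend to sections of $L$, and $L$ is generated by sections $\sigma_b$ with $|\sigma_b/s|(x)\le1$. Take $\psi=\log\max\{1,|g_a|,|\sigma_b/s|\}-1$.
\end{proof}

\subsection{Currents and their products}
A function is \emph{convex} if it is locally $G(\log|g_1|,\dots,\log|g_r|)$, with $G$ convex on $\R^r$ and the $g_i$ invertible. The $g_i$ can be taken to be rational functions, since they may be approximated at the point in question. A function is \emph{DC} if it is locally a difference of convex functions. Smooth functions are locally differences of smooth convex functions. Model functions are locally differences of convex model functions.

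A \emph{closed positive $(1,1)$-current} is a symmetric current $T$, closed for $d'$ and $d''$, such that $T\wedge\ddc v_1\wedge\dots\wedge\ddc v_{n-1}\ge0$ for all smooth convex local functions $v_i$. This is the weakest of the usual positivity conditions.

The Bedford--Taylor products of \cite[\S5.6]{CLD} extend this expression to convex $v_i$, by smoothing the functions $G$. The result is a positive Radon measure. It is local, symmetric and additive in the $v_i$, and continuous under their uniform convergence. By linearity it extends to DC functions and to curvatures of model metrics. Let $\Theta$ be a product of $n-2$ such factors, and let $f,g$ be DC functions, one of which has compact support. Then
\begin{equation}\label{eq:parts}
\int f\;T\wedge\ddc g\wedge\Theta=\int g\;T\wedge\ddc f\wedge\Theta .
\end{equation}
This follows from the smooth case by a partition of unity and by smoothing one function at a time. On an SNC model we have \cite[\S6.9]{CLD}
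\begin{equation}\label{eq:CL}
c_1(\cL_1)\wedge\dots\wedge c_1(\cL_n)=\sum_i b_i\,(E_i\cdot\cL_1\cdots\cL_n)\,\delta_{x_i}.
\end{equation}

We note that the measures with smooth convex factors determine $T$. Let $S\subset\Sym^2\bigwedge^{n-1}\R^r$ be the span of the squares of decomposable vectors, and let $S^\perp$ be its Euclidean complement. In an $n$-dimensional space every $(n-1)$-vector is decomposable. Hence the constant forms in $S^\perp$ vanish on all cells of a tropical chart. A test form is therefore the sum of an antisymmetric form, which $T$ kills, and of finitely many forms
\begin{equation}\label{eq:test}
\rho\;\ddc(\ell_1^2)\wedge\dots\wedge\ddc(\ell_{n-1}^2).
\end{equation}
Here $\rho$ is smooth with compact support in a chart, and the $\ell_i$ are linear in the $\log|g_j|$.

A \emph{model product} is an expression $\Theta=\ddc g_1\wedge\dots\wedge\ddc g_{n-1}$ with model functions $g_i$.

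\begin{lemma}\label{lem:convergence}
Let $(T_j)$ be a net of closed positive $(1,1)$-currents on $V$. Assume that $\int f\,T_j\wedge\Theta$ converges for every model function $f$ with compact support in $V$ and every model product $\Theta$. Then $T_j$ converges to a closed positive current $T$. Moreover, $T_j\wedge\Theta\to T\wedge\Theta$ on $C_c(V)$ for every product $\Theta$ of $n-1$ DC factors.

In particular, the numbers $\int f\,T\wedge\Theta$, for model functions $f$ with compact support and model products $\Theta$, determine $T$.
\end{lemma}

\begin{proof}
We work locally. Suppose first that all the factors come from convex model functions. The measures are then positive, so they converge by the density of the test functions. By linearity, the same holds for all model products.

Now argue by induction on the number of factors that do not come from model functions. Let $v$ and the $n-2$ factors of $\Theta'$ be convex. By \eqref{eq:parts},
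\[
\int f\,T_j\wedge\ddc v\wedge\Theta'=\int v\,T_j\wedge\ddc f\wedge\Theta'.
\]
The right side converges by induction. Positivity and density again give convergence of the measures.

By \eqref{eq:test}, the $T_j$ converge on every test form. The limit is symmetric, closed and positive, hence of order zero, so it is a current $T$. To identify the limit measures with the products of $T$, repeat the induction with smooth functions in place of model functions. The last assertion follows by taking a sequence that alternates between two currents.
\end{proof}

\subsection{Psh functions}

\begin{prop}\label{prop:psh}
A psh function $u$ on $V$ is locally integrable against smooth $(n,n)$-forms, and $\ddc u$ is a closed positive current. For a model function $f$ with compact support in $V$ and a model product $\Theta$,
\begin{equation}\label{eq:pairing}
\int f\,\ddc u\wedge\Theta=\int u\,\ddc f\wedge\Theta .
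\end{equation}
\end{prop}

\begin{proof}
We may assume that $w_j\searrow u$ on $V$, with $w_j$ as in Definition~\ref{def:psh}. Formula \eqref{eq:pairing} holds for $w_j$. Its right side is a finite sum over divisorial points, so it converges. By Lemma~\ref{lem:convergence}, $\ddc w_j$ converges to a closed positive current with the required pairings. By monotone convergence, it remains to prove that $u$ is locally integrable.

Near a point $y$, a smooth $(n,n)$-form is bounded in absolute value by a multiple of $(\ddc v)^n$, where $v=\sum(\log|g_i|)^2$ in a suitable chart. Choose $\psi$ for $y$ and this chart by Lemma~\ref{lem:exhaustion}. For $N$ large, $\tilde v=\max\{v,N\psi\}$ equals $v$ near $y$ and equals $v'=N\psi$ on $\{1/2\le\psi\le1\}$. On $\{\psi<1\}$ we have
\[
\int w_j\bigl((\ddc\tilde v)^n-(\ddc v')^n\bigr)
=\sum_{a=0}^{n-1}\int(\tilde v-v')\,\ddc w_j\wedge(\ddc\tilde v)^a\wedge(\ddc v')^{n-1-a}.
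\]
The right side converges by Lemma~\ref{lem:convergence}. The measure on the left is supported in $\{\psi\le1/2\}$, where $(\ddc v')^n$ is carried by finitely many divisorial points. Hence $u$ is integrable against $(\ddc\tilde v)^n$ on that set.
\end{proof}

We will use the continuity of envelopes and the orthogonality property in the following form.

\begin{thm}[{\cite[\S8]{BFJ16}, \cite[Appendix A]{BFJ15}, \cite[\S6.3]{BGJKM}}]\label{thm:envelope}
Let $F$ be a continuous metric on an ample line bundle on $X$, written additively. Let $w$ be the supremum of the semipositive metrics below $F$. Then $w$ is a uniform limit of FS metrics $v_j$, and $\int(F-w)(\ddc v_j)^n\to0$.
\end{thm}

\section{Products of currents with algebraic cycles}\label{sec:cycles}

From now on, $T$ is a closed positive $(1,1)$-current on $U$. Let $P$ be a homogeneous polynomial of degree $n-1$ in line bundles on a model. We write $T\wedge P$ for the measure obtained by substituting their curvatures.

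\subsection{Positivity on a tube}

\begin{lemma}\label{lem:ample}
Let $Y\subset\cX_0$ be a closed subset, and let $\cL_1,\dots,\cL_{n-1}$ be line bundles on $\cX$. On $\tube Y\cap U$, the measure $T\wedge\cL_1\cdots\cL_{n-1}$ is positive if all the $\cL_i$ are nef on $Y$. It is zero if one of them is numerically trivial on $Y$.
\end{lemma}

\begin{proof}
We first show that if $\cL|_Y$ is ample, then the weights of $\cL$ are convex near each $y\in\tube Y$. After taking a power, let $s_1,\dots,s_r$ generate $\cL|_Y$. Choose a very ample $\cA$ such that all sections of $(\cL\otimes\cA)|_Y$ lift to $\cX$. Let $a_0,\dots,a_q$ generate $\cA$, with $a_0$ nonzero at $\red(y)$. Lift $s_ja_l$ to a section $\sigma_{jl}$, and set $\sigma_j=\sigma_{j0}/a_0$.

The section $\sigma_{j0}a_l-\sigma_{jl}a_0$ vanishes on $Y$. So $\|\sigma_ja_l-\sigma_{jl}\|<1$ at $y$, and hence near $y$. On $\tube Y$ we have $\max\|\sigma_{jl}\|=\max\|a_l\|=1$. Thus $\max\|\sigma_j\|=1$ near $y$. The weight in a frame $s$ is then $\max_j\log|\sigma_j/s|$, which is convex.

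The first assertion follows by adding small multiples of $\cA$ to the $\cL_i$. For the second, suppose that $\cL_1$ is numerically trivial on $Y$. By linearity we may take the other factors ample. Apply the first assertion to $\cL_1$ and to $-\cL_1$.
\end{proof}

\subsection{Relations among divisors}
Let $Z$ be an integral projective $k$-variety of dimension at most $n$. Let $Z'$ run over its projective resolutions, and put $B=\varinjlim\Pic(Z')\otimes\Q$. Let $R$ be the quotient of $\Sym B$ by the ideal generated by
\begin{enumerate}
\item[(R0)] the elements of degree $n$;
\item[(R1)] the numerically trivial classes;
\item[(R2)] the products $D\cdot M$, where $D$ is an effective divisor on some $Z'$ and $M\in\Pic(Z')$ is numerically trivial on the support of $D$.
\end{enumerate}

\begin{prop}\label{prop:relations}
The algebra $\varinjlim\CH^*(Z')$ is generated by divisors. An element of $\Sym^{n-1}B$ whose image in $\varinjlim A^{n-1}(Z')$ is zero is also zero in $R$.
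\end{prop}

\begin{proof}
We proceed in three steps.

\smallskip
\noindent\textbf{Step 1. A Chern character with values in $R$.}
Let $V$ be a vector bundle on $Z'$. A full flag of its generic fiber extends to a flag of subbundles on a higher resolution. Let $L_i$ be the successive quotients. We claim that $\sum e^{L_i}\in R$ does not depend on the flag.

Two flags are joined by a chain in which each step changes one subspace. So it suffices to treat two generically distinct line subbundles $L,L'$ of a rank two bundle $W$. Let $D$ be the zero divisor of $L\to W/L'$. The two pairs of quotients are $(L,L'+D)$ and $(L',L+D)$. Their sums agree, and their products differ by $D\cdot(L-L')$. This is zero by (R2), because $L$ and $L'$ coincide along $D$. The claim follows.

The expression $\sum e^{L_i}$ is additive in exact sequences, as one sees by choosing adapted flags. The group $\varinjlim K_0(Z')$ is spanned by line bundles. We thus obtain a ring homomorphism $\varinjlim K_0(Z')\to R$ with $[L]\mapsto e^L$.

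The usual Chern character identifies $K_0(Z')\otimes\Q$ with $\CH^*(Z')$ \cite[Ex.~15.2.16]{Ful}. This proves the first assertion, and gives a ring homomorphism
\[
\kappa\colon\varinjlim\CH^*(Z')\longrightarrow R .
\]
Taking logarithms, we find $\kappa(c_1(L))=L$. It remains to show that $\kappa$ kills algebraically trivial classes of codimension $n-1$.

\smallskip
\noindent\textbf{Step 2. Classes supported on a divisor.}
Let $j\colon H\to Z'$ be a smooth divisor. Let $\theta,M_1,\dots,M_r\in\Pic(H)$, with $\theta$ numerically trivial and $r\ge0$. We show that
\begin{equation}\label{eq:gysin}
\kappa\bigl(j_*(\theta\cdot M_1\cdots M_r)\bigr)=0 .
\end{equation}

Let $M\in\Pic(H)$. We claim that there is a resolution $\pi\colon Z''\to Z'$ with the following property: on each prime component $Q$ of $\pi^*H$, the pullback of $M$ is the restriction of some $L_Q\in\Pic(Z'')$. Twisting by an ample bundle on $Z'$, we may assume that $M$ is generated by sections $s_1,\dots,s_q$. Let $J_i\subset\cO_{Z'}$ be the ideal of the subscheme $\{s_1=\dots=s_i=0\}$ of $H$. Choose $\pi$ such that $J_i\cO_{Z''}=\cO(-H_i)$ for all $i$. Then
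\[
\pi^*H=H_0\ge H_1\ge\dots\ge H_q=0 .
\]
On the divisor $H_{i-1}-H_i$, the section $s_i$ generates the line bundle $\pi^*M(-H_i)$. So $L_Q=\cO(H_i)$ works for every $Q$ in that divisor. The property persists on higher resolutions.

Choose $\pi$ that works for both $M$ and $M'=M+\theta$, with bundles $L_Q$ and $L'_Q$. Write $\pi^*H=Q_1+\dots+Q_p$, with repetitions, and put $C_a=Q_1+\dots+Q_{a-1}$. Filtering $\cO_{\pi^*H}$ gives, in $K_0(Z'')$,
\[
\pi^*[j_*M]=\sum_a\,[L_{Q_a}(-C_a)]\cdot\bigl(1-[\cO(-Q_a)]\bigr),
\]
and likewise for $M'$. The bundle $L_Q-L'_Q$ is numerically trivial on $Q$. By (R2), the classes $[j_*M]$ and $[j_*M']$ have the same image in $R$.

By Grothendieck--Riemann--Roch, $\operatorname{ch}(j_*M)$ is the product of $j_*(e^M)$ and the unit $(1-e^{-H})/H$. Hence $\kappa\bigl(j_*(e^M(e^\theta-1))\bigr)=0$. Replace $\theta$ by $m_0\theta$ and $M$ by $\sum m_iM_i$, with integers $m_i$. The coefficient of $m_0m_1\cdots m_r$ gives \eqref{eq:gysin}.

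\smallskip
\noindent\textbf{Step 3. Algebraically trivial classes.}
Call a class \emph{elementary} if it is a rational multiple of $i_*\theta$, where $i\colon S\to Z'$ is a smooth connected subvariety of dimension at most two and $\theta\in\Pic^0(S)$.

Elementary classes are killed by $\kappa$. If $S=Z'$, this is (R1). Otherwise, blow up $S$, whose codimension we call $c$ and whose normal bundle we call $N$. Let $j$ be the inclusion of the exceptional divisor, and $\xi=c_1(\cO(1))$. We have $\theta\cdot c_a(N)=0$ for $a\ge2$. By \cite[Prop.~6.7]{Ful}, the pullback of $i_*\theta$ is therefore
\[
j_*\bigl(\theta\cdot(\xi^{c-1}+c_1(N)\,\xi^{c-2})\bigr),
\]
where the second term is absent if $c=1$. Now apply \eqref{eq:gysin}.

A class of codimension $n-1$ on $Z'$ has dimension at most one. A zero-cycle of degree zero lies on a smooth connected curve, so it is elementary.

Algebraically trivial one-cycles are spanned by the images $z$ of classes $\theta\in\Pic^0(S)$, where $S$ is a resolution of a surface in $Z'$. Let $\pi\colon Z''\to Z'$ be an embedded resolution of that surface by smooth blow-ups. Since $\Pic^0$ is a birational invariant, $z=\pi_*z'$ with $z'$ elementary. The difference $\pi^*z-z'$ is algebraically trivial and lies in the kernel of $\pi_*$. By the blow-up formula, it is a sum of pullbacks of classes $\sum a_p\ell_p$ with $\sum a_p=0$. Here the points $p$ lie in one connected center, and $\ell_p$ is a line in the exceptional fiber over $p$.

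Each such class is elementary. Indeed, choose a smooth connected curve in the center through the points $p$, and a rank two subbundle of the normal bundle along this curve. The class is then a combination of fibers, of total degree zero, on the resulting ruled surface. Thus $\kappa(z)=0$.
\end{proof}

\subsection{The product with a cycle}

\begin{lemma}\label{lem:vanishing}
Let $y\in U$, and let $Z$ be the closure of $\red(y)$ in a model $\cX$.
\begin{enumerate}
\item Let finitely many line bundles on a resolution $Z'$ of $Z$ be given. There is a model over $\cX$ in which the closure of $\red(y)$ is $Z'$, and to which these line bundles extend.
\item Let $P$ be a homogeneous polynomial of degree $n-1$ in line bundles on $\cX$. If the class of $P$ in $A^{n-1}(Z')$ is zero for some resolution $Z'$, then $T\wedge P=0$ near $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The resolution $Z'$ is the blow-up of a proper closed subscheme of $Z$. Blow up $\cX$ along the same subscheme. This does not affect the generic point $\red(y)$, and the strict transform of $Z$ is $Z'$. Next, let $D$ be an effective divisor on $Z'$. Blowing up the model along $D$ leaves $Z'$ unchanged, and the exceptional divisor $\widetilde D$ restricts to $D$. Every line bundle on $Z'$ is a difference of two effective divisors, so (1) follows.

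(2) By (1), an element of $\Sym^{n-1}B$ can be lifted to a model and multiplied by $T$. By Lemma~\ref{lem:ample}, the germ at $y$ of the resulting measure is independent of the lift, and it vanishes on multiples of (R1). By Proposition~\ref{prop:relations}, it is enough to show that it vanishes on multiples of (R2). We may assume $n\ge3$.

Given $D$ and $M$ on $Z'$, take $\widetilde D$ as above and an extension $\cM$ of $M$. Let $\Theta$ be a product of $n-3$ further factors. For a model function $\rho$ with compact support in $\tube{Z'}\cap U$, formula \eqref{eq:parts} gives
\[
\int\rho\;T\wedge\ddc f_{\widetilde D}\wedge c_1(\cM)\wedge\Theta
=\int f_{\widetilde D}\;T\wedge\ddc\rho\wedge c_1(\cM)\wedge\Theta .
\]
Inside $\tube{Z'}$, the function $f_{\widetilde D}$ vanishes off the tube of the support of $D$. On that tube, the measure on the right is zero by Lemma~\ref{lem:ample}. So both sides vanish.
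\end{proof}

Let $E$ be a smooth component of the special fiber of a regular model $\cX$, and let $z\in A_1(E)=A^{n-1}(E)$. A \emph{presentation} of $z$ consists of the following data:
\begin{itemize}
\item a model $\cX'$ over $\cX$;
\item a smooth closed subvariety $W\subset\cX'_0$ that maps into $E$;
\item a homogeneous polynomial $P$ of degree $n-1$ in line bundles on $\cX'$, such that $P|_W$ is the pullback of $z$ in $A^{n-1}(W)$.
\end{itemize}

\begin{thm}\label{thm:product}
There is a unique signed Radon measure $T\wedge z$ on $\tube E\cap U$ that agrees with $T\wedge P$ on $\tube W\cap U$ for every presentation of $z$. It is linear in $z$ and has the following properties.
\begin{enumerate}
\item If $z$ is a product of nef classes, then $T\wedge z\ge0$.
\item If $z$ is numerically trivial, then $T\wedge z$ is supported at $x_E$.
\item Let $E'$ be a smooth component of a higher regular model that maps into $E$, and let $z'$ be the pullback of $z$. Then $T\wedge z'=T\wedge z$ on $\tube{E'}\cap U$.
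\item If $\tube E$ is relatively compact in $U$, then $T\wedge z$ has finite total variation.
\end{enumerate}
\end{thm}

\begin{proof}
The tubes of the presentations cover $\tube E\cap U$, by Proposition~\ref{prop:relations} and Lemma~\ref{lem:vanishing}(1). Suppose that $y$ lies in the tubes of two presentations. In a model dominating both, a resolution of the closure of $\red(y)$ maps to $W_1$ and to $W_2$, compatibly with the maps to $E$. So $P_1-P_2$ pulls back to zero. By Lemma~\ref{lem:vanishing}(2), the two measures agree near $y$. This proves existence, uniqueness and linearity.

For (1), extend the nef classes by Lemma~\ref{lem:vanishing}(1) and apply Lemma~\ref{lem:ample}.

For (2), let $y\ne x_E$. Then the closure of $\red(y)$ has dimension at most $n-1$. The pullback of $z$ to a resolution of it is zero or a zero-cycle of degree zero. So $z$ has a presentation near $y$ with $P=0$.

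Property (3) holds because a presentation of $z'$ is a presentation of $z$.

For (4), let $\cA$ be ample on $\cX$. By the Hodge index theorem, multiplication by $\cA^{n-2}$ is an isomorphism $N^1(E)_\Q\to N_1(E)_\Q$. So $z=z_0+\theta\cdot\cA^{n-2}$, with $z_0$ numerically trivial and $\theta$ a divisor class. The first term contributes a single atom. If $m\cA\pm\theta$ are nef on $E$, then (1) bounds the second by $m\,T\wedge\cA^{n-1}$, which is a Radon measure on all of $U$.
\end{proof}

\begin{definition}
If $x_E\in U$, we set $\gamma_E(T)(z)=(T\wedge z)(\{x_E\})$ for $z\in\Griff(E)$.
\end{definition}

Let $E'$ be the strict transform of $E$ under admissible blow-ups. Pullback identifies $\Griff(E)$ with $\Griff(E')$. By (3), it identifies $\gamma_E(T)$ with $\gamma_{E'}(T)$.

\section{Construction of the potential}\label{sec:potential}

\subsection{The degree of a current on a curve}
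A smooth component $E$ of the special fiber of a regular model is \emph{interior} if $\tube E$ is relatively compact in $U$. For such a component, we set
\[
\deg_E(z)=\int_{\tube E}f_E\;T\wedge z,\qquad z\in A_1(E).
\]
By Theorem~\ref{thm:product}(2), $\deg_E$ factors through numerical equivalence if and only if $\gamma_E(T)=0$.

Let $\pi$ be the blow-up of a smooth connected vertical center $Z$, of codimension at least two, which is contained in $E$ or transverse to it. Let $F$ be the exceptional divisor and $E'$ the strict transform of $E$. Then $f_E=f_{E'}+f_F$ if $Z\subset E$, and $f_E=f_{E'}$ otherwise. Theorem~\ref{thm:product}(3) gives
\begin{equation}\label{eq:blowup}
\deg_E(z)=\deg_{E'}(\pi^*z)+\deg_F(\pi^*z),
\end{equation}
where the last term is omitted if $Z\not\subset E$. When $Z\subset E$, the pullback of $z$ to $F$ is zero if $\dim Z<n-1$. It is a combination of fibers of $F\to Z$ if $\dim Z=n-1$.

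\begin{lemma}\label{lem:curve}
Let $E_1$ and $E_2$ be distinct interior components of an SNC model. Then $\deg_{E_1}$ and $\deg_{E_2}$ agree on the one-cycles of $E_1\cap E_2$.
\end{lemma}

\begin{proof}
The Chow group of one-cycles of the smooth variety $E_1\cap E_2$ is spanned by smooth curves. This is \cite{Hir} in dimension at least three, and Bertini's theorem in dimension two. Let $C$ be such a curve. Blow it up in the model, with exceptional divisor $F$, and let $E$ be either $E_1$ or $E_2$.

Let $\cA$ be ample on the original model. By \cite[Prop.~6.7]{Ful}, we have $\pi^*[C]=(F\cdot P)|_{E'}$ in $A_1(E')$. Here $P=1$ if $n=2$, and
\[
P=(-F)^{n-2}+a\,\cA\cdot(-F)^{n-3},\qquad a=\frac{\deg N_{C/E}}{\cA\cdot C},
\]
if $n\ge3$. Formula \eqref{eq:parts} gives $\deg_{E'}(F\cdot P)=\deg_F(E'\cdot P)$. Hence, by \eqref{eq:blowup},
\[
\deg_E(C)=\deg_F(\zeta),\qquad\text{where}\quad\zeta=(E'\cdot P)|_F+\pi^*[C]|_F .
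\]

We have $\zeta\cdot\cA=C\cdot\cA$. We also have $\zeta\cdot F=0$. Indeed, the two terms of $\zeta$ each contribute zero if $n\ge3$, and they contribute $(C^2)_E$ and $-(C^2)_E$ if $n=2$. Since $F$ is a projective bundle over a curve, these two numbers determine $\zeta\in A_1(F)$. Thus $\zeta$ is the same for $E_1$ and $E_2$.
\end{proof}

\subsection{Induction on blow-ups}
Until the end of Section~\ref{sec:reg}, we fix an SNC model $\cX$ and an interior component $E$. We assume that there is an $\R$-line bundle $\cM$ on $\cX$ such that
\begin{equation}\label{eq:hyp}
\deg_E(z)=\cM\cdot z\qquad\text{for all }z\in A_1(E).
\end{equation}

An \emph{$E$-model} is a model obtained from $\cX$ by admissible blow-ups with centers over $E$. By principalization, any two $E$-models are dominated by a third. Every divisorial point of $\tube E$ becomes a vertex after further such blow-ups of any given $E$-model, see \cite[Lemma~2.45]{KM}.

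For a vertical ideal $I$, the function $\min\{f_I,Nf_E\}$ is determined on an $E$-model. It equals $f_I$ on a given compact subset of $\tube E$ once $N$ is large. Hence, near such a subset, every model function agrees with one determined on an $E$-model. Applying this to $f_I-f_J$ shows that a model function with compact support in $\tube E$ is itself determined on an $E$-model.

\begin{thm}\label{thm:induction}
On every $E$-model $\cX'$ there is a unique vertical $\R$-divisor $D_{\cX'}$, exceptional over $\cX$, such that
\begin{equation}\label{eq:numerical}
\deg_{E'}(z)=(\cM+D_{\cX'})\cdot z
\end{equation}
for every component $E'$ over $E$ and every $z\in A_1(E')$. If $\pi\colon\cX''\to\cX'$ is a morphism of $E$-models, then $\pi_*D_{\cX''}=D_{\cX'}$ and $D_{\cX''}\le\pi^*D_{\cX'}$.
\end{thm}

\begin{proof}
We start with $D_\cX=0$. Assume that $D_{\cX'}$ has been constructed. Let $\pi\colon\cX''\to\cX'$ be an admissible blow-up with center $Z$ over $E$ and exceptional divisor $F$. Let $\ell$ be a line in a fiber of $F\to Z$. All such lines have the same class in $A_1(F)$. This class is a positive multiple of a product of $\dim Z$ ample classes from $Z$ and $n-1-\dim Z$ ample classes on $F$. Therefore $\deg_F(\ell)\ge0$. We set
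\begin{equation}\label{eq:step}
D_{\cX''}=\pi^*D_{\cX'}-\deg_F(\ell)\,F .
\end{equation}

For a component $G$ of $\cX''_0$ over $E$, put $\beta_G(z)=\deg_G(z)-(\cM+D_{\cX''})\cdot z$. We must show that all the $\beta_G$ vanish. Since $F\cdot\ell=-1$, we have $\beta_F(\ell)=0$. By Lemma~\ref{lem:curve}, the $\beta_G$ agree on curves that lie in two components.

Let $E'$ be a component of $\cX'_0$ over $E$, with strict transform $E''$. The space $A_1(E'')$ is spanned by the classes $\pi^*z$ and by lines contracted by $\pi$. The form $\beta_{E''}$ kills these lines, since they are fiber lines of $F$. For the other classes, we use the identity
\[
(F\cdot\pi^*z)_{E''}+(F\cdot\pi^*z)_F=0,
\]
whose last term is omitted if $Z\not\subset E'$. To check it, note that both terms vanish unless $Z$ is a divisor in $E'$. In that case they equal $Z\cdot z$ and $-Z\cdot z$.

Combining this identity with \eqref{eq:blowup} and the induction hypothesis, we get $\beta_{E''}(\pi^*z)+\beta_F(\pi^*z)=0$, with the same convention. The last term vanishes, because its argument is a multiple of $\ell$. Thus $\beta_{E''}=0$.

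Now choose $E'$ that contains $Z$. Then $E''\cap F$ surjects onto $Z$. So $A_1(F)$ is spanned by $\ell$ and by curves in $E''\cap F$, and $\beta_F=0$. This proves existence.

Next, let $\pi\colon\cX''\to\cX'$ be any morphism of $E$-models. Let $D_{\cX''}$ and $D_{\cX'}$ be exceptional divisors that satisfy \eqref{eq:numerical}, and put $N=\pi_*D_{\cX''}-D_{\cX'}$. Let $\cA$ be ample on $\cX'$. Computing $\int f_N\,T\wedge\cA^{n-1}$ on both models gives $N^2\cdot\cA^{n-1}=0$. The strict transform of $E$ does not occur in $N$, so $N=0$ by \eqref{eq:hodge}. This proves uniqueness and the pushforward formula.

Finally, every vertex of $\cX''$ over $E$ is reached from $\cX'$ by admissible blow-ups. So the inequality follows from \eqref{eq:step} and the pushforward formula.
\end{proof}

The real model functions $\varphi_{\cX'}=f_{D_{\cX'}}$ form a decreasing net. Let $\varphi$ be its limit. It agrees with $\varphi_{\cX'}$ at the vertices of $\cX'$. Fix an open set $V\subset\tube E$ on which $\cM$ has a weight $m$, and set
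\[
u_{\cX'}=m+\varphi_{\cX'},\qquad u=m+\varphi .
\]
Then $u$ is finite at the divisorial points of $V$.

\begin{cor}\label{cor:pairing}
Let $f$ be a real model function with compact support in $V$, determined on an $E$-model $\cX'$. Let $\Theta$ be a model product whose factors agree, near the support of $f$, with factors determined on $\cX'$. Then
\[
\int f\;T\wedge\Theta=\int f\,\ddc u_{\cX'}\wedge\Theta=\int u\,\ddc f\wedge\Theta .
\]
\end{cor}

\begin{proof}
By locality, we may assume that $\Theta$ is determined on $\cX'$. The function $f$ is a combination of the $f_{E'}$ with $E'$ over $E$. So the first equality follows from \eqref{eq:numerical} and \eqref{eq:CL}. For the second, integrate by parts, and use that $\ddc f\wedge\Theta$ is carried by the vertices of $\cX'$.
\end{proof}

\section{Regularization of the potential}\label{sec:reg}

We keep the notation above. This section is devoted to the following theorem.

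\begin{thm}\label{thm:potential}
The function $u$ is psh on $V$, and $T=\ddc u$ on $V$.
\end{thm}

Fix $x\in V$, and choose $L$, $s$ and $\psi$ by Lemma~\ref{lem:exhaustion}. Put $\Omega=\{\psi<1\}$ and $\rho=\max\{3/4-\psi,0\}$. We identify a metric on a power $L^N$ with its weight in the frame $s^N$.

Let finitely many FS weights be given. We call an $E$-model \emph{fine} for them if two conditions hold. First, it determines $\rho$. Second, near $\{\psi\le1\}$, each of these weights and $m$ agrees with a real model function determined on it. Every sufficiently high $E$-model is fine.

On a fine model we have $\rho\ge\rho(x_i)e_i$. Hence, if $\rho(x_i)>0$, the support of $e_i$ lies in $\{\psi\le3/4\}$. This support contains all the vertices adjacent to $x_i$, so they lie in $\Omega$.

\subsection{A comparison principle}

\begin{lemma}\label{lem:comparison}
Let $\chi$ and $v$ be FS weights, let $0<\varepsilon<1$, and put
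\[
h=\max\{(1-\varepsilon)u+\varepsilon\chi-v,\,0\}\qquad\text{on }\Omega .
\]
If $h$ vanishes where $\psi>1/2$, then
\[
\varepsilon^n\int_\Omega h\,(\ddc\chi)^n\le\int_\Omega h\,(\ddc v)^n .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be a product of $n-1$ factors, each equal to $\ddc\chi$ or to $\ddc v$. It suffices to prove that
\begin{equation}\label{eq:onestep}
\varepsilon\int_\Omega h\,\ddc\chi\wedge\Theta\le\int_\Omega h\,\ddc v\wedge\Theta ,
\end{equation}
and to apply this $n$ times.

Choose a model $\cX'$ that is fine for $\chi$ and $v$. Let $g$ be a real model function determined on $\cX'$ that equals $(1-\varepsilon)u_{\cX'}+\varepsilon\chi-v$ near $\{\psi\le1\}$. Put $g_i=g(x_i)$. Put $h_i=h(x_i)$ if $x_i\in\Omega$ and $h_i=0$ otherwise, and set $h'=\sum h_ie_i$. Then $h'\ge0$ has compact support in $\Omega$. Whenever $h_i>0$, we have $h_j=\max\{g_j,0\}$ for $j=i$ and for all vertices $x_j$ adjacent to $x_i$.

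Consider the symmetric matrix $c_{ij}=\int e_i\,\ddc e_j\wedge\Theta$. Its rows sum to zero. Suppose that $h_i>0$. Near the support of $e_i$, the measure $\ddc e_j\wedge\Theta$ is carried by the vertices of $\cX'$. So $c_{ij}$ is its mass at $x_i$. For $j\ne i$, this mass is zero unless $x_j$ is adjacent to $x_i$. It is nonnegative by \eqref{eq:CL}, because $e_j\ge0$ vanishes at $x_i$ and the factors of $\Theta$ come from nef models. Consequently,
\[
\int h'\,\ddc g\wedge\Theta=-\sum_{i<j}c_{ij}(h_i-h_j)(g_i-g_j)\le0 .
\]
The positivity of $T$ and Corollary~\ref{cor:pairing} now give
\[
0\le(1-\varepsilon)\int h'\,T\wedge\Theta
=(1-\varepsilon)\int h'\,\ddc u_{\cX'}\wedge\Theta
\le\int h'\,(\ddc v-\varepsilon\,\ddc\chi)\wedge\Theta .
\]
On $\Omega$, the last measure is carried by vertices of $\cX'$, where $h'=h$. This proves \eqref{eq:onestep}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:potential}}
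The set $\Omega_0=\{\psi\le-1/2\}$ is a compact neighborhood of $x$. We claim that for every $E$-model $\cX'$ and every $\eta>0$, there is an FS weight $v$ such that
\begin{equation}\label{eq:sandwich}
u<v\le u_{\cX'}+\eta\qquad\text{on }\Omega_0 .
\end{equation}

Choose an integer $N$ with $N>2|u_{\cX'}|$ on $\{\psi\le1\}$. Define a continuous metric $F$ on $L^N$ by $F=\max\{u_{\cX'},N\psi\}$ on $\Omega$ and $F=N\psi$ on $\{\psi\ge1/2\}$. Then $F=u_{\cX'}$ on $\Omega_0$. Let $w$ and $v_j$ be given by Theorem~\ref{thm:envelope}. We have $N\psi\le w\le F$. Adding constants that tend to zero, we may assume that $v_j\ge w$.

Let $y\in\Omega$ be a divisorial point. The bundle $L^N$ extends to an ample $\Q$-line bundle on some SNC model that has $y$ as a vertex. The corresponding FS weight $\chi$ satisfies $(\ddc\chi)^n(\{y\})>0$. Subtracting a constant, we assume that $\chi\le w$.

Fix $0<\varepsilon<1$, and let $h_j$ be the function of Lemma~\ref{lem:comparison} for $\chi$ and $v_j$. It vanishes where $\psi>1/2$, and $h_j\le F-w$ on $\Omega$. Hence
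\[
\varepsilon^n\,h_j(y)\,(\ddc\chi)^n(\{y\})\le\int(F-w)\,(\ddc v_j)^n\longrightarrow0 .
\]
Thus $(1-\varepsilon)u(y)+\varepsilon\chi(y)\le w(y)$. Letting $\varepsilon\to0$, we obtain $u\le w\le v_j$ at all divisorial points of $\Omega$.

Now let $p\in\Omega_0$ be arbitrary, and let $\cX''$ be fine for $v_j$. The vertices $x_i$ with $e_i(p)>0$ are pairwise adjacent, and one of them has $\rho(x_i)>0$. So they all lie in $\Omega$. Therefore
\[
u(p)-v_j(p)\le u_{\cX''}(p)-v_j(p)=\sum_i e_i(p)\bigl(u(x_i)-v_j(x_i)\bigr)\le0 .
\]
For large $j$, the weight $v_j$ plus a small positive rational constant satisfies \eqref{eq:sandwich}. The claim is proved.

Consider the family of FS weights, on powers of $L$, that exceed $u$ at every point of $\Omega_0$. Let $v$ and $v'$ be two of them. Since $u_{\cX'}\searrow u$ and $\Omega_0$ is compact, there are $\cX'$ and $\eta>0$ such that $u_{\cX'}+\eta\le\min\{v,v'\}$ on $\Omega_0$. By \eqref{eq:sandwich}, the family is directed downward and has infimum $u$ on $\Omega_0$. So $u$ is psh near $x$.

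Finally, by Corollary~\ref{cor:pairing} and Proposition~\ref{prop:psh}, the currents $T$ and $\ddc u$ have the same pairings with model functions and model products. They are equal by Lemma~\ref{lem:convergence}.\qed

\section{Proofs of the main theorems}\label{sec:proofs}

We start with an observation on tubes. Let $x$ be a point of an open set $U'$. Choose a model function $f\ge0$ with compact support in $U'$ and $f(x)>0$. On any SNC model that determines $f$, the point $\red(x)$ lies in a component of the divisor of $f$. The tube of this component is relatively compact in $U'$.

\subsection{Proof of Theorem B}
We first prove (2). Let $x\in\tube E$. Since $\gamma_E(T)=0$, the form $\deg_E$ is the intersection with a class $\alpha\in N^1(E)_\R$. Choose general very ample divisors $C_1,\dots,C_r$ on $E$ whose classes span $N^1(E)_\R$ and which do not contain $\red(x)$. Blow them up in the model, one after the other.

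These blow-ups are admissible. The strict transform of $E$ is isomorphic to $E$. It is still interior, it still contains $\red(x)$, and its obstruction is still zero. The exceptional divisors restrict on it to the $C_a$. So every class of $N^1(E)_\R$ is now the restriction of an $\R$-line bundle on the model, and \eqref{eq:hyp} holds. Theorem~\ref{thm:potential} gives a psh potential near $x$.

We turn to (1). By the observation above, admissible blow-ups make the tube of $E$ as small as we wish. They do not change $\gamma_E(T)$. So if $\gamma_E(T)=0$, a potential exists near $x_E$ by (2).

Conversely, assume that $T=\ddc u$ on a neighborhood $U'$ of $x_E$, and let $z\in\Griff(E)$. Choose a presentation of $z$ whose tube contains $x_E$, with polynomial $P$. Shrink $U'$ so that the line bundles occurring in $P$ have weights on it. Pass to a higher SNC model in which the component $E'$ of $x_E$ has tube relatively compact in $U'$. Then $P|_{E'}$ is the pullback of $z$, so it is numerically trivial. Theorem~\ref{thm:product}, together with \eqref{eq:pairing} and \eqref{eq:CL}, gives
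\[
f_{E'}(x_E)\,\gamma_E(T)(z)=\int f_{E'}\,T\wedge P=\int u\,\ddc f_{E'}\wedge P
=\sum_i b_i\,u(x_i)\,(E_i\cdot E'\cdot P)=0 .
\]
The sum runs over the components that meet $E'$. Thus $\gamma_E(T)=0$.\qed

\subsection{Proof of Theorem A}
Choose an SNC model in which $\red(x)$ lies in an interior component. Let $Z$ be the closure of $\red(x)$. Its function field embeds in the residue field of $\mathcal H(x)$, so $\dim Z\le2$.

If $Z$ is a component, put $E=Z$. Otherwise, principalize the ideal of $Z$, and stop after the first blow-up whose center contains $\red(x)$. The earlier blow-ups are isomorphisms over $\red(x)$, and all the centers lie over $Z$. So this center is the strict transform of $Z$. Let $E$ be its exceptional divisor, which is a projective bundle over a smooth variety of dimension at most two.

In both cases $E$ is interior, $x\in\tube E$ and $\Griff(E)=0$. We conclude by Theorem~B(2).\qed

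\subsection{Proof of Theorem C}
We use the following results of \cite{BFJ16}. An $\omega$-psh function is finite at divisorial points and is determined by its values there. It is the limit of a decreasing net of $\omega$-psh model functions, which may be taken FS. A decreasing limit of $\omega$-psh functions is $\omega$-psh unless it is identically $-\infty$. Evaluation at a divisorial point is continuous on $\PSH_\omega$, and $\PSH_\omega/\R$ is compact.

Let $\varphi\in\PSH_\omega$. By Proposition~\ref{prop:psh}, $\omega+\ddc\varphi$ is a closed positive current. For every model function $f$ and every product $\Theta$ of $n-1$ curvatures of model metrics, we have
\begin{equation}\label{eq:global}
\int f\,(\omega+\ddc\varphi)\wedge\Theta=\int f\,\omega\wedge\Theta+\int\varphi\,\ddc f\wedge\Theta .
\end{equation}
Taking $f=1$ shows that the degree is one. The last integral is a finite sum over divisorial points. So the map $\varphi\mapsto\omega+\ddc\varphi$ is continuous, by Lemma~\ref{lem:convergence}.

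Suppose that $\varphi$ and $\varphi'$ define the same current. On any SNC model, let $N$ be the vertical $\R$-divisor such that $f_N$ agrees with $\varphi-\varphi'$ at the vertices. Apply \eqref{eq:global} with $f=f_N$ and $\Theta=c_1(\cA)^{n-1}$, for an ample $\cA$. We get $N^2\cdot\cA^{n-1}=0$. By \eqref{eq:hodge}, $\varphi-\varphi'$ is constant on divisorial points. So the map is injective modulo constants.

Finally, let $T$ be a closed positive $(1,1)$-current of degree one. Take $\cX=\PP^n_{k[\![t]\!]}$ and $E=\PP^n_k$. Then $\tube E=\PP^{n,\an}$ and $f_E=1$. The space $A_1(E)$ is spanned by a line, so \eqref{eq:hyp} holds with $\cM=\cO(1)$. Let $\varphi=\lim\varphi_{\cX'}$ be the function of Section~\ref{sec:potential}. By Theorem~\ref{thm:potential}, $T=\omega+\ddc\varphi$.

It remains to see that $\varphi$ is globally $\omega$-psh. We run the argument of Section~\ref{sec:reg} with $\Omega=\Omega_0=\PP^{n,\an}$ and $\rho=1$. The weights $u$, $u_{\cX'}$, $\chi$ and $v$ are now read as metrics on $\cO(1)$, and $F=u_{\cX'}$. The expression $(1-\varepsilon)u_{\cX'}+\varepsilon\chi-v$ is then a global real model function, so no support condition is needed in Lemma~\ref{lem:comparison}. We obtain \eqref{eq:sandwich} on all of $\PP^{n,\an}$, with FS metrics on $\cO(1)$. Thus $\varphi$ is a decreasing limit of $\omega$-psh model functions, and $\varphi\in\PSH_\omega$.

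We have obtained a continuous bijection from a compact space to a Hausdorff space. It is a homeomorphism.\qed

\end{document}
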